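\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Products of free complexes that have small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a finite group $\Gamma$ acts freely on a complex $X$, then $\ind X$ is the least $n$ such that $X$ maps equivariantly to the join of $n+1$ copies of $\Gamma$. For the diagonal action on a product,
\[
\ind(X\times Y)\le\min\{\ind X,\ind Y\}.
\]
The topological Hedetniemi conjecture, which comes from work of Matsushita and Wrochna, asserts that equality holds when $\Gamma=\Z/2$. We disprove it. For every nontrivial finite group $\Gamma$, every $\varepsilon>0$ and all large $n$, we construct finite free $\Gamma$-complexes $X$ and $Y$ of index $n$ with $\ind(X\times Y)\le\varepsilon n$. In particular, only finitely many antipodal spheres are multiplicative. The proof rests on the vanishing of long composites of maps that are trivial on a collection of test objects. We end with some open problems.
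\end{abstract}

\subjclass[2020]{55M20; 55P91, 55M30, 05C15}
\keywords{Equivariant index, Hedetniemi's conjecture, killing length}

\maketitle

\section{Introduction}

The index of a space $X$ with a free involution is the least $n$ for which there is an equivariant map from $X$ to the antipodal sphere $S^n$. It measures how much of the Borsuk--Ulam theorem holds for $X$, and it is a basic source of lower bounds for chromatic numbers of graphs. For an arbitrary finite group $\Gamma$, the index $\ind X$ is defined in the same way, with $S^n$ replaced by the join $E_n\Gamma$ of $n+1$ copies of $\Gamma$. A product $X\times Y$ with the diagonal action maps to both of its factors, so its index is at most that of either one. This paper answers two questions: (1) Does the formula
\begin{equation}\tag{$*$}
\ind(X\times Y)=\min\{\ind X,\ind Y\}
\end{equation}
hold for all finite free $\Z/2$-complexes? (2) For which finite groups does it hold? The affirmative answer to (1) is known as the topological Hedetniemi conjecture. It says that each sphere $S^m$ is \emph{multiplicative}: if $X\times Y$ maps equivariantly to $S^m$, then so does $X$ or $Y$.

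The conjecture arose when Matsushita \cite{Mat} and Wrochna \cite{Wr} proved that $(*)$ for $\Z/2$ would follow from Hedetniemi's conjecture on the chromatic number of a product of graphs. Their work also shows that $S^1$ is multiplicative. Hedetniemi's conjecture was then disproved by Shitov \cite{Sh}. It fails asymptotically \cite{HW}, and counterexamples to its weak form have been announced by Raanes \cite{Ra}. Since the implication runs from graphs to spaces, these statements do not decide $(*)$. For question (2), Bui and Daneshpajouh \cite{BD} showed that $(*)$ can hold only if $\Gamma$ is a cyclic $p$-group or a generalized quaternion $2$-group. As far as we know, no counterexample was known for any group of prime order.

We show that $(*)$ fails for \emph{every} nontrivial finite group, and by an arbitrarily large factor. Given $\varepsilon>0$, for all large $n$ there are finite free complexes with
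\[
\ind X=\ind Y=n\qquad\text{and}\qquad\ind(X\times Y)\le\varepsilon n
\]
(Theorem \ref{thm:main}). The method comes from the work of Arkowitz and Strom \cite{AS} on maps that are trivial on a collection $\F$ of test spaces. They show that a composite of such maps is null once its length reaches the $\F$-killing length of the domain. They also bound a killing length by a logarithm, using the stable range to double the connectivity at each step. We apply both arguments to equivariant Euler classes.

The paper is arranged as follows. Section 2 sets up $\F$-trivial maps and Euler classes for a group of prime order $p$. In Section 3 we show that the vanishing of a stable Euler class bounds the index, up to a logarithmic factor. The next two sections construct the two factors. In Section 4 we take $X$ to be a lens space, whose large index is detected by $K$-theory. We show that a low power of its Euler class is divisible by a prescribed smash power of a stable map $\theta$ which is zero in mod $p$ homology. In Section 5 we construct $Y$, whose large index is detected by mod $p$ homology. On $Y$, a low power of the Euler class is annihilated by that same smash power of $\theta$. In Section 6 we multiply these two relations to obtain the main theorem. Section 7 contains problems.

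We now fix our conventions. A \emph{free $\Gamma$-complex} is a CW complex $Z$ on which $\Gamma$ acts by freely permuting the cells. Its $d$-skeleton is $Z^d$, and $Z^{-1}=\emptyset$. A finite free complex is equivariantly homotopy equivalent to a finite simplicial one, so it does not matter which kind is used in $(*)$. A free complex of dimension at most $n$ maps equivariantly to any $(n-1)$-connected $\Gamma$-space. Therefore $\ind Z\le\dim Z$, and $E_n\Gamma$ can be replaced in the definition by any $(n-1)$-connected free complex of dimension $n$. In particular, twisting the action by an automorphism of $\Gamma$ does not change the index. Since $E_n\Gamma\to E_{n+1}\Gamma$ is null-homotopic, we also have
\begin{equation}\label{eq:skel}
\ind Z^{d+1}\le\ind Z^d+1 .
\end{equation}

Throughout, $p$ is a prime, $G=\Z/p$, and $\lambda$ is the standard one-dimensional complex representation of $G$. The unit sphere, unit disk and one-point compactification of a representation $V$ are $S(V)$, $D(V)$ and $S^V$. Thus $\ind Z<2m$ if and only if there is a $G$-map $Z\to S(m\lambda)$. Homology and cohomology have coefficients in $\mathbb F_p$ unless stated otherwise, $H$ is the mod $p$ Eilenberg--MacLane spectrum, and $\Sph$ is the sphere spectrum.

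We use only Borel equivariant homotopy theory. A \emph{$G$-spectrum} is a local system of spectra on $BG$, that is, a functor from $BG$ to the $\infty$-category of spectra, and $[\ ,\ ]^G$ denotes homotopy classes of maps of these. We regard $G$-spaces in the same way, and we usually omit $\Sigma^\infty$. A spectrum with no specified action has the trivial action. Two standard facts will be used.
\begin{enumerate}
\item[(i)] If $Z$ is a free $G$-complex, then $[Z_+\wedge U,T]^G$ is the group of homotopy classes of maps between the pullbacks of $U$ and $T$ to $Z/G$.
\item[(ii)] If $A$ is built from finitely many free $G$-cells of dimension at most $N$ and $T$ is $N$-connected, then $[A,T]^G=0$.
\end{enumerate}

\section{$\F$-trivial maps and Euler classes}

The following notions are the equivariant stable forms of those in \cite{AS}.

\begin{defn}
Let $\F$ be a collection of $G$-spectra. A $G$-map $T\to T'$ is \emph{$\F$-trivial} if $[A,T]^G\to[A,T']^G$ is zero for all $A\in\F$. We write $\kl_\F(Z)\le t$ if there are cofiber sequences
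\[
A_m\longrightarrow Z_m\longrightarrow Z_{m+1}\qquad(0\le m<t)
\]
with $A_m\in\F$, $Z_0=Z$ and $Z_t\simeq *$.
\end{defn}

\begin{lem}\label{lem:ghost}
If $\kl_\F(Z)\le t$ and each map in $T_0\to T_1\to\cdots\to T_t$ is $\F$-trivial, then $[Z,T_0]^G\to[Z,T_t]^G$ is zero.
\end{lem}

\begin{proof}
For any map $Z_m\to T_m$, the composite to $T_{m+1}$ is null on $A_m$, so it extends to $Z_{m+1}$. By induction, each composite $Z\to T_0\to T_t$ factors through $Z_t$.
\end{proof}

This is the argument of \cite[Thm.~3.3]{AS}. In triangulated categories it is called the ghost lemma; see \cite{Ch}.

\begin{exm}\label{ex:sphere}
Let $V$ be a representation and let
\[
\F(V,t)=\{\,S(V)_+\wedge S^{mV}\mid 0\le m<t\,\}.
\]
The complement of $S(mV)$ in $S((m+1)V)$ is equivariantly homeomorphic to $S(V)\times mV$. Hence $S((m+1)V)_+/S(mV)_+\cong S(V)_+\wedge S^{mV}$. Taking $Z_m=S(tV)_+/S(mV)_+$ gives $\kl_{\F(V,t)}(S(tV)_+)\le t$.
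\end{exm}

\begin{defn}
The \emph{Euler class} $e_Y$ of a $G$-space $Y$ is defined by the cofiber sequence of $G$-spectra
\[
Y_+\longrightarrow\Sph\xrightarrow{\ e_Y\ }\widetilde Y .
\]
The \emph{homological Euler class} $h_Y$ is the composite $\Sph\to\widetilde Y\to H\wedge\widetilde Y$. For a $G$-map $\gamma:\Sph\to T$ and a $G$-space $Z$, we write $\gamma|Z$ for the composite $Z_+\to\Sph\to T$. If $\gamma|Z=0$, we say that $\gamma$ \emph{vanishes on $Z$}.
\end{defn}

Both Euler classes are natural in $Y$. If $Y$ is a pointed $G$-space, then $\widetilde Y\simeq\Sigma Y$, naturally for pointed maps. The Euler class of $S(V)$ is the inclusion $a_V:S^0\to S^V$, and $a_{V\oplus W}=a_V\wedge a_W$. So if $a_{m\lambda}$ vanishes on $Z$, then so does $a_{m'\lambda}$ for all $m'\ge m$.

\begin{lem}\label{lem:large}
Let $Y'$ be a $G$-space such that $h_{Y'}$ vanishes on $S(m\lambda)$, where $m\ge1$. Then there is a finite free $G$-complex $Y$ with a $G$-map $Y\to Y'$ and
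\[
\ind Y=\dim Y=2m-1 .
\]
If $p=2$, then $Y$ can be taken to be a closed smooth manifold.
\end{lem}

\begin{proof}
Put $N=2m-1$. By hypothesis, $S(m\lambda)_+\to\Sph\to H$ lifts to a $G$-map $S(m\lambda)_+\to H\wedge Y'_+$. Extend it $H$-linearly and take homotopy orbits. This shows that the surjection
\[
H_N(S(m\lambda)/G)\longrightarrow H_N(BG)\cong\mathbb F_p
\]
factors through the natural map $H_N(Y'_{hG})\to H_N(BG)$. So there is a finite complex $B$ of dimension $N$ and a map $B\to Y'_{hG}$ such that $H_N(B)\to H_N(BG)$ is nonzero. When $p=2$ we may take $B$ to be a closed manifold, by Thom's theorem that mod $2$ homology classes are represented by manifolds.

Let $Y$ be the induced $G$-cover of $B$. It maps to $Y'$. If $\ind Y<N$, then $B\to BG$ factors up to homotopy through the $(N-1)$-dimensional complex $E_{N-1}G/G$, which is impossible.
\end{proof}

\section{From Euler classes to the index}

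If there is a $G$-map $Z\to S(V)$, then $a_V$ vanishes on $Z$. The converse is classical when $\dim Z\le2\dim V-3$; see \cite{CJ}. Our complexes lie far outside this range. We reach them by applying the classical argument repeatedly, and doubling the range each time.

\begin{lem}\label{lem:double}
Let $V$ have real dimension $k\ge3$, and let $Z$ be a finite free $G$-complex on which $a_V$ vanishes. For each $d\ge-1$ there is a $G$-map
\[
Z^{2d+2k-1}\longrightarrow S(V)*Z^d .
\]
\end{lem}

\begin{proof}
Let
\[
J=\bigl(Z\times S(V)\bigr)\cup\bigl(Z^d\times D(V)\bigr).
\]
Collapsing $Z\times S(V)$ to $S(V)$ gives a $G$-map $J\to S(V)*Z^d$. The covering $J\to J/G$ is pulled back from $Z\to B=Z/G$. It therefore suffices to find a homotopy section of $J/G\to B$ over $B^{2d+2k-1}$.

The space $J$ is the homotopy pushout of
\[
Z\times S(V)\longleftarrow Z^d\times S(V)\longrightarrow Z^d .
\]
So the homotopy fiber $J_b$ over $b\in B$ is the join of $S(V)$ with a homotopy fiber of $Z^d\to Z$. The latter is $(d-1)$-connected (empty if $d=-1$). Hence $J_b$ is $s$-connected, where $s=d+k-1\ge1$.

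Let $Q_b$ be the homotopy fiber of $\Omega^\infty\Sigma^\infty(J_b)_+\to\Omega^\infty\Sph$ over the point $1$. There is a natural map $J_b\to Q_b$. After a choice of base point it becomes the stabilization map $J_b\to\Omega^\infty\Sigma^\infty J_b$, which is $(2s+1)$-connected by Freudenthal's theorem.

Since $a_V$ vanishes on $Z$, the map $S(V)_+\to\Sph$ has a section when pulled back to local systems on $B$. Composing with the fiberwise inclusion $S(V)\to J_b$, we obtain a section of the fibration over $B$ with fibers $Q_b$. By obstruction theory it lifts, over $B^{2s+1}$, to the fibration with fibers $J_b$. Finally, $2s+1=2d+2k-1$.
\end{proof}

\begin{thm}\label{thm:log}
Let $Z$ be a finite free $G$-complex on which $a_{m\lambda}$ vanishes, where $m\ge2$. If $i\ge1$ and $\dim Z<2m(2^i-1)$, then $\ind Z<2mi$.
\end{thm}

\begin{proof}
Let $k=2m$, $d_0=-1$ and $d_{l+1}=2d_l+2k-1$. Lemma \ref{lem:double} and induction on $l$ give $G$-maps $Z^{d_l}\to S(lm\lambda)$. Since
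\[
d_i+1=(2^i-1)(2k-2)\ge2m(2^i-1),
\]
we have $Z^{d_i}=Z$.
\end{proof}

\begin{rem}
This induction is modeled on the logarithmic bound for the killing length with respect to suspensions in \cite[Prop.~3.5]{AS}.
\end{rem}

\section{Lens spaces}

In this section we construct the first factor of the product.

\begin{defn}
A free $G$-complex $X$ is \emph{$H^2$-trivial} if its classifying map induces the zero homomorphism $H^2(BG)\to H^2(X/G)$.
\end{defn}

This property is unchanged when the action is twisted by an automorphism of $G$. It says that the line bundle on $X/G$ associated to $\lambda$ has zero first Chern class mod $p$.

Let $\xi$ be the standard one-dimensional complex representation of $\Z/p^2$. Let $L_M$ be the quotient of $S(M\xi)$ by the subgroup of order $p$. It is a lens space of dimension $2M-1$, on which the quotient group $G$ acts freely. The following estimate is well known; compare \cite{St,Me}.

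\begin{prop}\label{prop:lens}
The $G$-complex $L_M$ is $H^2$-trivial. If $M>pk$, then $\ind L_M\ge2k$.
\end{prop}

\begin{proof}
The representation $\lambda$ pulls back to $\xi^p$, and $c_1(\xi^p)=p\,c_1(\xi)$. This proves the first assertion.

A $G$-map $L_M\to S(k\lambda)$ gives a $\Z/p^2$-map $S(M\xi)\to S(k\xi^p)$. The $K$-theory Euler class $(1-\xi^p)^k$ is then zero in
\[
K_{\Z/p^2}(S(M\xi))=R(\Z/p^2)/\bigl((1-\xi)^M\bigr)
\]
\cite[\S2.7]{At}. Send $\xi$ to a primitive $p^2$-th root of unity $\zeta$. We find that $(1-\zeta)^M$ divides $(1-\zeta^p)^k$ in $\Z[\zeta]$. The element $1-\zeta$ is prime, and $1-\zeta^p$ is a unit times $(1-\zeta)^p$. Hence $M\le pk$.
\end{proof}

Let $\A$ be the mod $p$ Steenrod algebra, and let $\A(0)\subset\A(1)\subset\cdots$ be the usual finite sub-Hopf algebras, whose union is $\A$. We use the following theorem of Mitchell \cite{Mi}: \emph{for every $p$ and $h$ there is a finite complex whose reduced mod $p$ cohomology is a nonzero free $\A(h)$-module.}

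\begin{lem}\label{lem:line}
For each $r\ge2$ there is a finite spectrum $K$, with a map $u:\Sph\to K$ that is nonzero in homology, having the following property. Suppose that each map in a sequence of spectra
\[
T_0\longrightarrow T_1\longrightarrow\cdots\longrightarrow T_k
\]
is zero in cohomology, and that $T_0$ is finite with cells of dimension less than $k(r-1)$. Then $[T_k,K]\to[T_0,K]$ is zero.
\end{lem}

\begin{proof}
Choose $h$ so that $\A(h)$ and $\A$ agree in degrees less than $r$, and take the suspension spectrum of Mitchell's complex. Its Bockstein homology vanishes, so its integral homology is finite. Let $K$ be its $p$-primary wedge summand, shifted so that its lowest homology is in degree $0$. The Hurewicz theorem provides $u$.

We construct a tower $K=K_0\leftarrow K_1\leftarrow\cdots$ of bounded below spectra whose homotopy groups are finite $p$-groups, such that $H^*K_s$ is $\A(h)$-free and is zero in degrees less than $s(r-1)$. Given $K_s$, let $W$ be the graded vector space spanned by an $\A(h)$-basis of $H^*K_s$. This basis defines a map $K_s\to I_s$, where $I_s$ is a finite type product of suspensions of $H$. In cohomology it induces a surjection $\A\otimes W\to H^*K_s$ which is an isomorphism on $\A(h)\otimes W$. The kernel is therefore isomorphic, as a left $\A(h)$-module, to $(\A/\A(h))\otimes W$. Here $\A/\A(h)$ is the quotient by the submodule $\A(h)$. It is zero in degrees less than $r$, and it is free because $\A$ has an $\A(h)$-basis containing $1$ (Milnor--Moore). Let $K_{s+1}$ be the fiber of $K_s\to I_s$. Its cohomology is this kernel shifted down by one degree, so the induction continues.

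Every composite $T_{l-1}\to T_l\to I_s$ is null. Hence a map $T_l\to K_s$ lifts to $K_{s+1}$ after restriction to $T_{l-1}$. After $k$ steps, we see that any composite $T_0\to T_k\to K$ lifts to $K_k$. The homotopy groups of $K_k$ vanish in degrees less than $k(r-1)$, so the lift is null.
\end{proof}

\begin{thm}\label{thm:X}
For each $r\ge2$ there is a finite spectrum $C$ and a map $\theta:C\to\Sph$, zero in homology, with the following property. If $X$ is an $H^2$-trivial finite free $G$-complex with $\dim X<kr$, then for every $c\ge1$ the class $a_{ck\lambda}|X$ factors equivariantly as
\[
X_+\longrightarrow C^{\wedge c}\wedge S^{ck\lambda}\xrightarrow{\ \theta^{\wedge c}\wedge1\ }S^{ck\lambda}.
\]
\end{thm}

\begin{proof}
Let $\theta:C\to\Sph$ be the fiber of the map $u$ of Lemma \ref{lem:line}. It is zero in homology because $u$ is injective in homology. Consider the Thom spectra
\[
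T_l=\bigl(X_+\wedge S^{(l-k)\lambda}\bigr)_{hG}\qquad(0\le l\le k)
\]
over $X/G$. Under the Thom isomorphisms, the map $T_{l-1}\to T_l$ induced by $a_\lambda$ acts on $H^*(X/G)$ as multiplication by $c_1(\lambda)$, which is zero. The cells of $T_0$ have dimension at most $\dim X-2k<k(r-1)$. By Lemma \ref{lem:line}, the composite
\[
T_0\longrightarrow T_k=(X/G)_+\longrightarrow\Sph\xrightarrow{\ u\ }K
\]
is null. Under the adjunction $[T_0,K]\cong[X_+,K\wedge S^{k\lambda}]^G$, this composite corresponds to $(u\wedge1)\circ(a_{k\lambda}|X)$. So $a_{k\lambda}|X$ lifts to a $G$-map $x:X_+\to C\wedge S^{k\lambda}$. The required map is the diagonal $X_+\to(X_+)^{\wedge c}$ followed by $x^{\wedge c}$.
\end{proof}

\begin{rem}
Lemma \ref{lem:line} is an elementary case of the vanishing line theorems for the Adams spectral sequence; see \cite{MW}. Comparing the Adams filtration of an Euler class with a vanishing line is the method by which Stolz \cite{St} bounded the index of $L_M$ for $p=2$. Meyer \cite{Me} treated odd primes. By passing from $\Sph$ to $K$ we obtain a line of arbitrarily small slope, and the conclusion becomes divisibility instead of vanishing.
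\end{rem}

\section{Spaces of null-homotopies}

We turn to the second factor. Fix an integer $t\ge1$ and a map $\theta:C\to\Sph$ which is zero in homology, where $C$ is a finite spectrum. Put $c=2t^2$. We will show that the universal $G$-space on which $\theta^{\wedge c}$ annihilates $a_{j\lambda}$ has index at least $2tj-1$ when $j$ is large.

Let $\varphi:\Sph\to C^\vee$ be the Spanier--Whitehead dual of $\theta$. It too is zero in homology, so $H\wedge\varphi$ is null as a map of $H$-modules. Choose $q\ge0$ such that the cells of $C^\vee$ have dimension at least $-q$, and let $j>cq$. For $0\le i\le c$ define
\[
U_i=(C^\vee)^{\wedge i}\wedge S^{j\lambda}.
\]
These $G$-spectra are connected by the maps $\varphi\wedge1:U_i\to U_{i+1}$. Let $\gamma_i:\Sph\to U_i$ be the image of $\gamma_0=a_{j\lambda}$. Since $2j-cq-1\ge j$, each $\Sigma^{-1}U_i$ is $(j-1)$-connected.

Let $Y_i$ be the $G$-space of paths from $0$ to $\gamma_i$ in $\Omega^\infty U_i$, that is, the homotopy pullback of
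\[
*\xrightarrow{\ 0\ }\Omega^\infty U_i\xleftarrow{\ \gamma_i\ }* .
\]
Then $\gamma_i$ vanishes on $Y_i$, and there are $G$-maps $Y_0\to Y_1\to\cdots\to Y_c$.

We need the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ \cite{Go,AK}. This is a tower of functors from spectra to spectra,
\[
\Sigma^\infty\Omega^\infty E\longrightarrow\cdots\longrightarrow P_2E\longrightarrow P_1E\longrightarrow P_0E=* ,
\]
with the following two properties. The fiber of $P_sE\to P_{s-1}E$ is naturally equivalent to $(E^{\wedge s})_{h\Sigma_s}$. If $E$ is $(j-1)$-connected with $j\ge1$, then the fiber of $\Sigma^\infty\Omega^\infty E\to P_sE$ is $((s+1)j-1)$-connected.

\begin{lem}\label{lem:trivial}
For $0\le i\le c-2t$, the map $H\wedge\widetilde Y_i\to H\wedge\widetilde Y_{i+2t}$ is $\F(j\lambda,t)$-trivial.
\end{lem}

\begin{proof}
Let $A=S(j\lambda)_+\wedge S^{mj\lambda}$ with $0\le m<t$. It is built from free $G$-cells of dimension at most $2tj-1$.

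The map $\gamma_0$ becomes null when pulled back to $S(j\lambda)/G$. A choice of null-homotopy induces compatible null-homotopies of all the $\gamma_l$. Over $S(j\lambda)/G$, it therefore identifies the sequence of local systems $Y_l$ with the sequence of pointed local systems $\Omega^\infty\Sigma^{-1}U_l$. By fact (i) there are isomorphisms
\[
[A,H\wedge\widetilde Y_l]^G\cong[A,\Sigma H\wedge\Sigma^\infty\Omega^\infty\Sigma^{-1}U_l]^G
\]
compatible with the maps that increase $l$. Write
\[
R(s,l)=[A,\Sigma H\wedge P_s(\Sigma^{-1}U_l)]^G .
\]
The connectivity of the tower and fact (ii) show that $[A,H\wedge\widetilde Y_l]^G$ injects into $R(2t,l)$. So it is enough to prove that $R(2t,i)\to R(2t,i+2t)$ is zero.

For $s\ge1$ there is a natural equivalence
\[
H\wedge(E^{\wedge s})_{h\Sigma_s}\simeq\bigl((H\wedge E)^{\wedge_H s}\bigr)_{h\Sigma_s}.
\]
The right side is a functor of the $H$-module $H\wedge E$, and it takes the zero module to zero. The map $H\wedge\Sigma^{-1}U_l\to H\wedge\Sigma^{-1}U_{l+1}$ is the smash product of $H\wedge\varphi$ with $\Sigma^{-1}U_l$. It thus factors through zero as a map of $H$-modules with $G$-action. Consequently $U_l\to U_{l+1}$ induces an equivariantly null map on each layer of the tower, after smashing with $H$.

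Suppose now that $y\in R(2t,l)$ has zero image in $R(s-1,l)$, where $1\le s\le2t$. Its image in $R(s,l)$ comes from the $s$-th layer, so its image in $R(s,l+1)$ is zero. Since $R(0,i)=0$, induction shows that every element of $R(2t,i)$ has zero image in $R(s,i+s)$. The case $s=2t$ is the assertion.
\end{proof}

\begin{thm}\label{thm:Y}
With $\theta$, $t$ and $c=2t^2$ as above, for every sufficiently large $j$ there is a finite free $G$-complex $Y$ such that
\begin{enumerate}
\item[(a)] $\ind Y=\dim Y=2tj-1$, and
\item[(b)] the composite
\[
Y_+\wedge C^{\wedge c}\longrightarrow C^{\wedge c}\xrightarrow{\ \theta^{\wedge c}\ }\Sph\xrightarrow{\ a_{j\lambda}\ }S^{j\lambda}
\]
is equivariantly null.
\end{enumerate}
If $p=2$, then $Y$ can be taken to be a closed smooth manifold.
\end{thm}

\begin{proof}
Let $j>cq$. By Lemma \ref{lem:trivial}, the map $H\wedge\widetilde Y_0\to H\wedge\widetilde Y_c$ is a composite of $t$ maps which are $\F(j\lambda,t)$-trivial. By Example \ref{ex:sphere} and Lemma \ref{lem:ghost}, it induces zero on $[S(tj\lambda)_+,-]^G$. It carries $h_{Y_0}$ to $h_{Y_c}$, so $h_{Y_c}$ vanishes on $S(tj\lambda)$.

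Lemma \ref{lem:large} now gives a complex $Y$, or a manifold if $p=2$, which satisfies (a) and maps to $Y_c$. Hence $\gamma_c$ vanishes on $Y$. The composite in (b) is adjoint to $\gamma_c|Y$ under Spanier--Whitehead duality, and so it is null.
\end{proof}

\begin{rem}
The exponent $c$ depends only on $t$, and not on $\theta$. This allows us to choose $\theta$ after $c$ in the next section.
\end{rem}

\section{The index of a product}

We first show that a single complex $Y$ has a product of small index with every $H^2$-trivial complex of comparable dimension.

\begin{thm}\label{thm:product}
Let $G=\Z/p$ and $t\ge1$. For every sufficiently large $j$ there is a finite free $G$-complex $Y$ with $\ind Y=\dim Y=2tj-1$ such that
\[
\ind(X\times Y)<4j\,\lceil\log_2(2pt)\rceil
\]
for every $H^2$-trivial finite free $G$-complex $X$ of dimension at most $2ptj+1$. If $p=2$, then $Y$ can be taken to be a closed smooth manifold.
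\end{thm}

\begin{proof}
Put $c=2t^2$ and $r=4ptc$. Let $\theta:C\to\Sph$ be the map given by Theorem \ref{thm:X} for this $r$. For large $j$, let $Y$ be given by Theorem \ref{thm:Y}, and put $k=\lfloor j/c\rfloor$. If $j$ is large enough, then
\[
kr\ge4ptj-r>2ptj+1\ge\dim X .
\]
So $a_{ck\lambda}|X$ lifts through $\theta^{\wedge c}\wedge1$ to a $G$-map $x:X_+\to C^{\wedge c}\wedge S^{ck\lambda}$. The restriction of $a_{(j+ck)\lambda}$ to $Y\times X$ is then the composite
\[
Y_+\wedge X_+\xrightarrow{\ 1\wedge x\ }Y_+\wedge C^{\wedge c}\wedge S^{ck\lambda}\xrightarrow{\ \psi\wedge1\ }S^{j\lambda}\wedge S^{ck\lambda},
\]
where $\psi$ is the null map of Theorem \ref{thm:Y}(b). Since $ck\le j$, it follows that $a_{2j\lambda}$ vanishes on $X\times Y$.

Let $i=\lceil\log_2(2pt)\rceil$. Then
\[
\dim(X\times Y)\le2(p+1)tj<4j(2pt-1)\le4j(2^i-1).
\]
Theorem \ref{thm:log} with $m=2j$ gives $\ind(X\times Y)<4ji$.
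\end{proof}

We can now answer both questions of the introduction.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a nontrivial finite group and let $\varepsilon>0$. For every sufficiently large $n$ there are finite free $\Gamma$-complexes $X$ and $Y$ with
\[
\ind X=\ind Y=n\qquad\text{and}\qquad\ind(X\times Y)\le\varepsilon n .
\]
\end{thm}

\begin{proof}
Suppose first that $\Gamma=G=\Z/p$. Choose $t$ so that $2\lceil\log_2(2pt)\rceil<\varepsilon t$. For large $n$, put $j=\lceil(n+1)/(2t)\rceil$. Let $Y$ be as in Theorem \ref{thm:product}, and let $X=L_{ptj+1}$. By Proposition \ref{prop:lens}, $X$ is $H^2$-trivial, has dimension $2ptj+1$, and has index at least $2tj$. Thus $X$ and $Y$ both have index at least $n$. Since $j/n\to1/(2t)$, for large $n$ we have
\[
\ind(X\times Y)<4j\,\lceil\log_2(2pt)\rceil\le\varepsilon n .
\]
By \eqref{eq:skel} we can replace $X$ and $Y$ by skeleta of index exactly $n$. This does not increase the index of the product. The same bound holds if the action on $X$ is twisted by an automorphism of $G$, because Theorem \ref{thm:product} applies equally to the twisted complex.

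In general, choose a subgroup $G\subseteq\Gamma$ of prime order, take the $G$-complexes $X$ and $Y$ just constructed, and set
\[
X'=\Gamma\times_GX,\qquad Y'=\Gamma\times_GY .
\]
A $\Gamma$-map $X'\to E_m\Gamma$ is the same thing as a $G$-map $X\to E_m\Gamma$. As a $G$-complex, $E_m\Gamma$ is free, $m$-dimensional and $(m-1)$-connected. So induction from $G$ to $\Gamma$ preserves the index, and $\ind X'=\ind Y'=n$.

The product $X'\times Y'$ is the disjoint union of the preimages of the $\Gamma$-orbits in $\Gamma/G\times\Gamma/G$. Its index is the largest of the indices of these pieces. The stabilizer of $(G,gG)$ is $G\cap gGg^{-1}$, which is either trivial or equal to $G$. In the first case the piece maps to $\Gamma$ and has index $0$. In the second case it is induced from $X\times Y$, with the action on $Y$ twisted by an automorphism of $G$. Twisting the whole product by the inverse automorphism moves the twist to $X$ and preserves the index. So every piece has index at most $\varepsilon n$.
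\end{proof}

For involutions, the counterexamples can be taken to be manifolds.

\begin{cor}\label{cor:sphere}
For every sufficiently large $m$, the antipodal sphere $S^m$ is not multiplicative. Indeed, there are a real projective space $X$ and a closed smooth manifold $Y$, each with a free involution, such that $X\times Y$ maps equivariantly to $S^m$ but neither $X$ nor $Y$ does.
\end{cor}

\begin{proof}
Follow the first paragraph of the preceding proof with $p=2$, $\varepsilon=1/2$ and $n=m+1$, and do not pass to skeleta. Then $X=L_{2tj+1}=\mathbb{RP}^{4tj+1}$, with the involution induced by multiplication by $\sqrt{-1}$. By Theorem \ref{thm:product}, $Y$ can be taken to be a closed manifold.
\end{proof}

\section{Problems}

Our results are asymptotic, and they leave the following questions open.

\begin{enumerate}
\item[1.] What is the least $m$ for which $S^m$ is not multiplicative? In particular, is $S^2$ multiplicative?
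\item[2.] Let $f(n)$ be the least index of a product of two finite free $\Z/2$-complexes of index $n$. Theorem \ref{thm:main} says that $f(n)/n\to0$. Determine the growth of $f$. Is it bounded?
\item[3.] The complex $Y$ of Theorem \ref{thm:Y} is obtained from a homology class in a space of null-homotopies. Can a familiar space, such as a Stiefel manifold, serve as the second factor in Corollary \ref{cor:sphere}?
\item[4.] For fixed $m$, is the logarithmic dependence on $\dim Z$ in Theorem \ref{thm:log} of the correct order?
\end{enumerate}

\end{document}
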